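# Differential graded algebras versus ring spectra, over fields and without torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer the two questions of Dugger and Shipley on topological equivalence. Over every field of positive characteristic, and over $\mathbb Z$ with torsion-free homology, there are smooth proper dgas that are equivalent as ring spectra but are neither quasi-isomorphic nor derived Morita equivalent. They are even equivalent as $MU$-algebras, which proves a conjecture of Bayındır and Land. We also determine the first degree in which topological equivalence and quasi-isomorphism can differ. Finally, we construct an $\mathbb F_p$-linear triangulated category that is topological but not algebraic.

## 1. Introduction

A ring up to coherent homotopy is a ring spectrum, and a strict model for it is a differential graded algebra (dga). The basic problem is whether a strict model exists and whether it is unique.

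In degrees $0$ and $1$, a dga is a crossed bimodule. Aldrovandi [A] proved that every stack of regular Ann-categories is presented by a crossed bimodule, and that all morphisms are given by butterflies between presentations. So the strict model is unique in this range. Correspondingly, third Shukla cohomology embeds in third Mac Lane cohomology [JP].

Two dgas are *topologically equivalent* if their underlying ring spectra are equivalent.

**Previous results.** Dugger and Shipley [DS] found topologically equivalent dgas that are not quasi-isomorphic, and showed that none exist over $\mathbb Q$. Their examples are dgas over $\mathbb Z$ with $p$-torsion homology. They asked:

1. Are there examples with torsion-free homology?
2. Are there examples over a field?

Bayındır found examples for the analogous problem about $E_\infty$-algebras [B1] and proved uniqueness for certain classes of dgas [B2]. Bayındır and Land [BL] found infinitely many topologically equivalent dgas with homology $\mathbb F_p[x]$, of which only the formal one is an $\mathbb F_p$-dga. They conjectured that there are non-quasi-isomorphic dgas that are equivalent as $MU$-algebras. Triangulated categories over fields of characteristic zero with several enhancements are constructed in [RSV]; there the equivalence is one of homotopy categories.

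As for existence, Schwede [S] distinguishes topological from algebraic triangulated categories by torsion invariants, which give no obstruction in an $\mathbb F_p$-linear category. Non-algebraic triangulated categories over fields are known in characteristic zero [RV] and in positive characteristic [DM, HL, Z]. The latter are not topological.

**New results.** Fix a prime $p$. For a dga $A$ over $\mathbb Z$, write $A_k=k\otimes^{\mathbb L}_{\mathbb Z}A$.

**Theorem A.** *There are dgas $A$ and $B$ over $\mathbb Z$, where $A$ has zero differential, is free of finite rank, and is concentrated in degrees $0$ and $2p-1$, with the following properties. Let $k$ be $\mathbb Z$ or any field of characteristic $p$.*

1. *$A_k$ and $B_k$ are equivalent as $MU$-algebras, hence topologically equivalent. The equivalence is $k$-linear on homology.*
2. *They are not quasi-isomorphic, even as dgas over $\mathbb Z$.*
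3. *They are smooth and proper over $k$, and their perfect derived categories have full exceptional collections.*
4. *They are not derived Morita equivalent over $k$. If $k$ is a field, their Hochschild cohomologies have different dimensions. If $k$ is finite, they are not derived Morita equivalent over $\mathbb Z$.*

This answers both questions of [DS] and proves the conjecture of [BL].

**Theorem B.**

1. *Suppose a dga has homology in degrees $0,\dots,2p-2$, that $(p-1)!$ acts invertibly on its homology, and that $H_{2p-2}$ has no $p$-torsion. Then every dga topologically equivalent to it is quasi-isomorphic to it over $\mathbb Z$.*
2. *Over every field of characteristic $p$ there are dgas with finite-dimensional homology in degrees $0,\dots,2p-2$ that are topologically equivalent but not quasi-isomorphic over $\mathbb Z$.*

Consider dgas with homology in degrees $0,\dots,n$. Theorems A and B show that topological equivalence implies quasi-isomorphism over $\mathbb Z$ in exactly the following ranges.

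| Class of dgas | Range |
|---|---|
| over a field of characteristic $p$ | $n\le 2p-3$ |
| torsion-free homology | $n\le 2$ |

**Theorem C.** *There is a small stable $\infty$-category whose homotopy category is $\mathbb F_p$-linear and has no dg enhancement, even over $\mathbb Z$. Thus an $\mathbb F_p$-linear topological triangulated category need not be algebraic.*

The category we construct for Theorem C has infinite-dimensional morphism spaces.

**Method.** We encode a cohomology class of a finite complex in an algebra of finite rank. Changing the linear structure then acts on that class by a Steenrod operation. The use of incidence algebras comes from Gerstenhaber and Schack [GS]. Comparing two unit maps into one ring spectrum is an idea of [DS, B1], and gluing along an exotic functor is an idea of [RV].

**Conventions.** Gradings are homological and tensor products are derived. We identify $k$-dgas with $E_1$-algebras over the Eilenberg–Mac Lane spectrum $k$ [Sh]. We write $\hom$ for mapping spectra. Put $q=2p-1$. Let $\mathcal P^1$ be the first Steenrod power ($Sq^2$ if $p=2$), and let $\delta:\mathbb F_p\to\mathbb Z[1]$ be the Bockstein.

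## 2. A finite algebra that detects cohomology operations

Let $\Lambda$ be $\mathbb Z$ or $\mathbb F_p$. Let $X$ be an $(m-1)$-connected finite complex with $m\ge3$, and let $c\in H^m(X;\Lambda)$. Choose a finite poset $P$ with $|P|\simeq X$. Regard $c$ as a map of constant functors on $P$, and set
$$C=\operatorname{fib}(c:\Lambda\to\Lambda[m])\in\operatorname{Fun}(P,\operatorname{Mod}_\Lambda).$$

The normalized chains on the posets $P_{\le x}$ form a finite projective resolution of the constant functor $\Lambda$. Take the mapping fibre of a cocycle representing $c$. This represents $C$ by a complex $C_d\to\dots\to C_0$ of functors whose values are free modules of finite rank.

**The cube construction.** Put $Q=P\times\{0,1\}^d$, so that $|Q|\simeq X$. Define $V$ on $Q$ by
$$V(x,1^j0^{d-j})=C_{d-j}(x),$$
and by zero at the other vertices of the cube. The maps in the cube directions are the differentials. All squares commute because the differential squares to zero. The total cofibre of $V$ in the cube directions is $C$.

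**The algebra $R$.** Form the $\Lambda$-linear category with objects $Q\sqcup\{w\}$ and morphisms
$$\operatorname{Hom}(x,y)=\Lambda\quad(x\le y),\qquad \operatorname{Hom}(w,x)=V(x),\qquad \operatorname{Hom}(w,w)=\Lambda.$$
All other morphism groups are zero, and composition is given by $Q$ and $V$. Let $R$ be the direct sum of these groups. It is an ordinary $\Lambda$-algebra, free of finite rank. Its representable modules $Y(x)$ and $W$ form a full exceptional collection, and $\operatorname{Hom}(W,Y(-))=V$.

Now let $E$ be an $E_\infty$-ring with homotopy in degrees $0,\dots,m-2$, and let $\eta_0,\eta_1:\Lambda\to E$ be $E_\infty$-maps. Write $M^{(i)}=E\otimes_{\eta_i}M$ for extension of scalars and $\eta_i^*$ for restriction. Say that $c$ *separates* $\eta_0$ and $\eta_1$ if
$$\eta_0c\notin(\pi_0E)^\times\cdot\eta_1c\qquad\text{in }E^m(X).$$

**Lemma 2.1.** *If $c$ separates $\eta_0$ and $\eta_1$, then $C^{(0)}\not\simeq C^{(1)}$ in $\operatorname{Fun}(P,\operatorname{Mod}_E)$.*

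*Proof.* There are fibre sequences
$$E[m-1]\to C^{(i)}\to E\xrightarrow{\eta_ic}E[m].$$
The first term is $\tau_{\ge m-1}C^{(i)}$ and the third is $\tau_{\le m-2}C^{(i)}$. An equivalence $C^{(0)}\simeq C^{(1)}$ would therefore identify $\eta_0c$ with $\eta_1c$, up to automorphisms of the constant functor $E$. These automorphisms are the units of $E^0(X)$, and $E^0(X)=\pi_0E$ by the connectivity of $X$. ∎

**Proposition 2.2.** *If $c$ separates $\eta_0$ and $\eta_1$, then no map of $\Lambda$-algebras $R\to\eta_1^*R^{(0)}$ induces the canonical map $R\to\pi_0E\otimes R$ on $\pi_0$.*

*Proof.* Such a map extends to a map of $E$-algebras $\Phi:R^{(1)}\to R^{(0)}$ that is the identity on $\pi_0$. Both sides are finite free $E$-modules, so $\Phi$ is an equivalence.

Base change gives modules $W^{(i)}$ and functors $Y^{(i)}:Q\to\operatorname{Perf}(R^{(i)})$ with
$$\hom(W^{(i)},Y^{(i)}(-))\simeq V^{(i)}.$$
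Put $Y'=\Phi_!Y^{(1)}$. The homotopy category of finitely generated projective modules over a connective ring spectrum is the category of such modules over its $\pi_0$. Hence $\Phi_!W^{(1)}\simeq W^{(0)}$, and $Y'$ and $Y^{(0)}$ are isomorphic as functors to the homotopy category.

We claim that $Y'\simeq Y^{(0)}$ as coherent diagrams. The space of natural transformations $Y'\to Y^{(0)}$ is the limit of the spaces
$$\operatorname{Map}(Y'(x),Y^{(0)}(y)),\qquad x\le y,$$
over the twisted arrow category of $Q$. That category has classifying space $|Q|\simeq X$. Each of these spaces underlies a free $E$-module of rank one, and all transition maps are $E$-linear equivalences.

The limit is thus the space of sections of a fibration over $X$ with $(m-2)$-truncated fibre $\Omega^\infty E$. The space $B\operatorname{Aut}(\Omega^\infty E)$ is $(m-1)$-truncated and $X$ is $(m-1)$-connected. So the fibration is trivial, and evaluation of sections at a point is an equivalence.

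Choose a section whose value at one identity arrow generates the corresponding $E$-module. By connectedness, its value at every arrow is a generator. It is therefore a natural equivalence, which proves the claim.

It follows that $V^{(1)}\simeq V^{(0)}$ in $\operatorname{Fun}(Q,\operatorname{Mod}_E)$. Taking total cofibres contradicts Lemma 2.1. ∎

**Our test space.** From now on, except in Remark 4.1, take $\Lambda=\mathbb Z$, $m=2p+1$ and
$$X=S^m\cup_\alpha e^{m+2p-2}\cup_p e^{m+2p-1}.$$
Here $\alpha\in\pi_{m+2p-3}(S^m)$ is an element of order $p$ detected by $\mathcal P^1$, and $X$ is the cofibre of an extension of $\alpha$ to the mod $p$ Moore space. Let $c$ generate $H^m(X;\mathbb Z)$. Then:

- $\mathcal P^1c\ne0$;
- $\delta\mathcal P^1c$ generates $H^{m+q}(X;k)=k/pk$ for every commutative ring $k$;
- $H^{2p}(X;\mathbb F_p)=0$.

## 3. Proof of Theorem A

### 3.1. An exotic unit

Let $D=\mathbb Z[\varepsilon]/\varepsilon^2$ with $|\varepsilon|=q$, and let $\eta_0:\mathbb Z\to D$ be its usual unit. As an $E_\infty$-ring, $D$ is the trivial square-zero extension $\mathbb Z\oplus\mathbb Z[q]$.

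**Lemma 3.1.** *There is an $E_\infty$-map $\eta_1:\mathbb Z\to D$ whose underlying map of spectra is $(\mathrm{id},\delta\mathcal P^1)$. The restrictions of $\eta_0$ and $\eta_1$ along $MU\to\mathbb Z$ are homotopic as $E_\infty$-maps.*

*Proof.* The $E_\infty$-ring $K=\tau_{\le2p-2}(\mathbb Z_{(p)}\otimes_{\mathbb S}\mathbb Z)$ has homotopy $\mathbb Z_{(p)}$ in degree $0$, $\mathbb F_p$ in degree $2p-2$, and nothing else. It is a square-zero extension of $\mathbb Z_{(p)}$ [HA, 7.4.1.28], and the left unit splits it. The right unit therefore defines an $E_\infty$-derivation $\partial$ of $\mathbb Z$ over $\mathbb S$ with values in $\mathbb F_p[2p-2]$.

The underlying cohomology operation of $\partial$ is nonzero, because its $\mathbb Z_{(p)}$-linear extension is nonzero on $\pi_{2p-2}K$. After rescaling, it is the generator $\mathcal P^1$ of $H^{2p-2}(H\mathbb Z;\mathbb F_p)$. Let $\eta_1$ correspond to the derivation $\delta\partial$.

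The $E_\infty$ cotangent complex of $MU$ is $MU\otimes ku[2]$ [BM]. So the restriction of $\delta\partial$ to $MU$ is a class in $H^{2p-3}(ku;\mathbb Z)$, and this class is killed by $p$. The torsion in this group is that of $H_{2p-4}(ku;\mathbb Z)$.

The Hurewicz map $\pi_{2p-4}ku\to H_{2p-4}(ku;\mathbb Z)$ is a $p$-local isomorphism, since the first $p$-torsion in $\pi_*\mathbb S$ is in degree $2p-3$. Hence there is no $p$-torsion, and the restricted derivation is null. ∎

For $k$ as in Theorem A, put $E_k=k\otimes_{\eta_1}D$. We also write $\eta_i$ for the composites $\mathbb Z\to D\to E_k$.

**Lemma 3.2.** *The class $c$ separates $\eta_0,\eta_1:\mathbb Z\to E_k$.*

*Proof.* The map $\eta_1$ and the inclusion of $\tau_{\ge q}D$ split the $\mathbb Z$-module $\eta_1^*D$ as $\mathbb Z\oplus\mathbb Z[q]$. In these coordinates $\eta_1=(\mathrm{id},0)$ and $\eta_0=(\mathrm{id},-\delta\mathcal P^1)$. Thus, in the $k$-module
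$$E_k^m(X)=H^m(X;k)\oplus H^{m+q}(X;k),$$
the second coordinate of $\eta_1c$ is zero and that of $\eta_0c$ is not. ∎

### 3.2. The dgas

Let $\Gamma$ be the graded path algebra over $\mathbb Z$ with vertex idempotents $e,f$, an arrow $u\in f\Gamma e$ of degree $0$, an arrow $v\in e\Gamma f$ of degree $q$, and the relation $uv=0$. It has basis $e,f,u,v,vu$. The element $vu$ is central, so $\varepsilon\mapsto vu$ makes $\Gamma$ a $D$-algebra with $e\Gamma e=D$.

Consider the $D$-algebra $\mathbf A=\Gamma\otimes_{\eta_0}R$, and define
$$A=\eta_0^*\mathbf A,\qquad B=\eta_1^*\mathbf A.$$
Thus $A$ is the graded ring $\Gamma\otimes R$ with zero differential, and $B$ is a second $\mathbb Z$-algebra structure on the same ring spectrum.

**Proof of (1).** For $k=\mathbb Z$, this is immediate from Lemma 3.1.

For $k=\mathbb F_p$, consider the $D$-algebra $\Gamma'=\mathbb F_p\otimes_{\eta_1}\Gamma$. We claim that the $\mathbb Z$-dga $\eta_0^*\Gamma'$ is formal. Its homology is $\mathbb F_p\otimes T$ in degree $0$, where $T=\mathbb Z\{e,f,u\}$, and $M=\mathbb F_p\{v,vu\}$ in degree $q$. It is classified by a Postnikov invariant in the derived Hochschild cohomology group $HH^{q+2}(\mathbb F_p\otimes T/\mathbb Z,M)$ [DS, §3].

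The standard two-term bimodule resolution of the path algebra $T$ gives
$$\operatorname{RHom}_{T^e}(T,M)=[\,eMe\oplus fMf\to fMe\,]=\mathbb F_p.$$
So the group in question is $HH^{q+2}(\mathbb F_p/\mathbb Z,\mathbb F_p)$. It vanishes because $HH^*(\mathbb F_p/\mathbb Z,\mathbb F_p)$ is polynomial on a class of degree $2$ and $q+2$ is odd. This proves the claim.

The $D$-algebra $\Gamma'\otimes_{\eta_0}R$ therefore restricts to $A_{\mathbb F_p}$ along $\eta_0$. By construction it restricts to $B_{\mathbb F_p}$ along $\eta_1$. Now apply Lemma 3.1.

For a general field $k$ of characteristic $p$, choose a $p$-basis $(x_i)$. Then $\mathbb F_p[x_i]\to k$ is relatively perfect. Lurie's lifting theorem for relatively perfect maps [L, Theorem 5.2.5], applied to the monoid algebra $\mathbb S[x_i]$ and the ideal $(p)$, gives a connective $E_\infty$-ring $\mathbb S_k$ with $\mathbb F_p\otimes_{\mathbb S}\mathbb S_k\simeq k$. Hence
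$$G\otimes_{\mathbb F_p}k\simeq G\otimes_{\mathbb S}\mathbb S_k\tag{3.1}$$
for every $\mathbb F_p$-dga $G$. Tensor the equivalence for $\mathbb F_p$ with $\mathbb S_k$. The result is $k$-linear on homology, because $\pi_0\mathbb S_k\to k$ is onto. ∎

**Proof of (2).** Suppose $B_k\simeq A_k$ over $\mathbb Z$. Then the truncation $B_k\to H_0B_k$ has a section as a map of $\mathbb Z$-algebras. Apply base change along this section to the projective module given by the idempotent $e\otimes1$. On endomorphism algebras we obtain a map of $\mathbb Z$-algebras
$$k\otimes R\to eB_ke\simeq\eta_1^*(E_k\otimes_{\eta_0}R)$$
that is the identity on $\pi_0$. Its restriction to $R$ contradicts Proposition 2.2 and Lemma 3.2. ∎

**Proof of (3).** Let $S$ be the cofibre of $v:f\Gamma[q]\to e\Gamma$. It is a copy of $\mathbb Z$ at the vertex $e$. We have
$$\hom(f\Gamma,S)=0,\qquad \hom(S,S)=\mathbb Z=\hom(f\Gamma,f\Gamma).$$
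So $S$ and $f\Gamma$ form a full exceptional collection. Their external products with the representable $R$-modules form one for $A$.

The conditions defining a full exceptional collection over $\mathbb Z$ involve only the stable $\infty$-category. So the same objects form one for $B$, and both collections base change to $k$.

Properness is clear. Each dga is Morita equivalent to a finite directed dg category with perfect morphism complexes and endomorphisms $k$. The reduced bar resolution of such a category is finite, which gives smoothness. ∎

**Proof of (4).** We first work over $\mathbb F_p$, using the Euler derivation as in Kaledin's formality criterion [K]. Let $H=H_0\oplus H_q$ be the homology of $B_{\mathbb F_p}$. For degree reasons, a minimal $A_\infty$-model has only one higher operation,
$$\mu:H_0^{\otimes(q+2)}\to H_q.$$
By (2), the class $[\mu]\in HH^{q+2}(H_0,H_q)$ is nonzero.

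Give weight $w$ to a Hochschild cochain of $H$ that raises degree by $wq$. Then $w\le1$, and a cochain of weight $w$ with $s$ inputs has cohomological degree $s-wq$. So each cohomological degree contains only finitely many weights. The part of weight one is the Hochschild complex of $H_0$ with coefficients in $H_q$.

The Hochschild differential of the minimal model is $d_0+[\mu,-]$. Here $d_0$ is the differential for the graded algebra $H$ and preserves weight, while $[\mu,-]$ raises weight by one. We obtain a convergent spectral sequence
$$E_1=HH^*(A_{\mathbb F_p}/\mathbb F_p)\ \Longrightarrow\ HH^*(B_{\mathbb F_p}/\mathbb F_p).$$
The derivation $\omega$ that is $0$ on $H_0$ and the identity on $H_q$ satisfies $d_1[\omega]=\pm[\mu]\neq0$. Both sides have finite total dimension by (3). After extending scalars, we get
$$\dim HH^*(B_k/k)<\dim HH^*(A_k/k)$$
for every field $k$ of characteristic $p$.

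This excludes a Morita equivalence over such a field. It also excludes one between $A$ and $B$ over $\mathbb Z$, since that could be reduced modulo $p$.

Finally, let $k$ be finite, and let $G$ be $A$ or $B$. Since $G$ is smooth and proper over $\mathbb Z$, the Hochschild cochain complexes satisfy
$$HH(G_k/\mathbb Z)\simeq HH(G/\mathbb Z)\otimes_{\mathbb Z}HH(k/\mathbb Z).$$
The last factor has one copy of $k$ in each even cohomological degree $\ge0$. Hence
$$HH^j(G_k/\mathbb Z)\cong\bigoplus_{i\ge0}HH^{j-2i}(G_k/k).$$
The orders of these groups for two large consecutive values of $j$ determine $\dim HH^*(G_k/k)$. These orders are invariant under Morita equivalence over $\mathbb Z$. ∎

## 4. Proof of Theorem B

**Part (1).** Put $n=2p-2$. For a non-negatively graded dga $G$, let $LG$ be the quotient of the good truncation $\tau_{\le n}G$ by the $p$-power torsion in $H_nG$. This subgroup is a dg ideal. The functor $L$ preserves quasi-isomorphisms.

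Let $G$ satisfy the hypotheses, so that $G\simeq LG$. The action map $\mathbb Z\otimes_{\mathbb S}G\to G$ is a map of $\mathbb Z$-algebras. It is split as a map of spectra, with fibre $(\mathbb Z/\mathbb S)\otimes_{\mathbb S}G$.

After inverting $(p-1)!$, the lowest homotopy group of $\mathbb Z/\mathbb S$ is $\mathbb Z/p$, in degree $n$. So the action map is an isomorphism on homology below degree $n$. In degree $n$ it is onto, with kernel killed by $p$. Therefore
$$G\simeq L(\mathbb Z\otimes_{\mathbb S}G).$$
The right side depends only on the underlying ring spectrum. ∎

**Part (2).** Let $K=\tau_{\le2p-2}(\mathbb F_p\otimes_{\mathbb S}\mathbb F_p)$, with left unit $\lambda_1$ and right unit $\lambda_0$. Put
$$G=K\otimes_{\lambda_0}R_{\mathbb F_p},\qquad G_i=k\otimes_{\mathbb F_p}\lambda_i^*G.$$
The $k$-dgas $G_0$ and $G_1$ have finite-dimensional homology in the stated degrees. They are topologically equivalent by (3.1). The truncation $G_0\to H_0G_0=R_k$ has an evident section.

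On the other hand, $G_1=\eta_1^*(E\otimes_{\eta_0}R)$, where $E=\tau_{\le2p-2}(k\otimes_{\mathbb S}\mathbb F_p)$ and $\eta_1,\eta_0$ come from its left and right units. The operation $\mathcal P^1$ extends to a $k$-linear map $E\to k[2p-2]$. This map kills $\eta_1c$ and sends $\eta_0c$ to $\mathcal P^1c\ne0$.

So $c$ separates the two units. By Proposition 2.2, $G_1\to H_0G_1$ has no section over $\mathbb Z$. Hence $G_0\not\simeq G_1$. ∎

**Remark 4.1.** If quasi-isomorphisms are required to be $\mathbb F_p$-linear, uniqueness already fails for crossed bimodules. Repeat the last proof with $\Lambda=k=\mathbb F_p$, $K=\mathbb F_p\otimes_{\mathbb Z}\mathbb F_p$ and $X=S^3\cup_pe^4$, using the mod $p$ Bockstein in place of $\mathcal P^1$. The two units agree on $\mathbb Z$. We obtain two $\mathbb F_p$-dgas with homology in degrees $0$ and $1$ that are quasi-isomorphic over $\mathbb Z$ but not over $\mathbb F_p$.

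## 5. Proof of Theorem C

We construct an exact functor that looks $\mathbb F_p$-linear on each object, but has no dg model with the same property. We then glue two categories along it. Compare Vologodsky's functors [V], which have dg models over $\mathbb Z$ but not over $\mathbb F_p$.

Let $\Pi=\mathbb F_pP$ be the incidence algebra, and put
$$\mathcal C=\operatorname{Fun}(P,\operatorname{Perf}\mathbb F_p)=\operatorname{Perf}\Pi,\qquad \widetilde{\mathcal C}=\operatorname{Fun}(P,\operatorname{Perf}\mathbb Z).$$
Let $\rho:\widetilde{\mathcal C}\to\mathcal C$ be reduction modulo $p$, with right adjoint $\rho_*$. Call an object *liftable* if it lies in the essential image of $\rho$. Let $\mathcal L\subset h\mathcal C$ be the full subcategory of liftable objects.

An exact functor $F:\mathcal C\to\operatorname{Ind}\mathcal C$ is a $\Pi$-bimodule over $\mathbb S$. We say *linear* for $\mathbb F_p$-linear, so linear functors are complexes of $\Pi$-bimodules over $\mathbb F_p$. Every exact functor gives a graded bifunctor on $h\mathcal C$,
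$$F(L,N)=\pi_*\hom(L,FN).$$

### 5.1. Balanced functors

A linear stable $\infty$-category has a natural nullhomotopy $h$ of $p\cdot\mathrm{id}$. For an exact functor $F$, the nullhomotopies $hF$ and $Fh$ differ by a transformation $t_F:F[1]\to F$. Call $F$ *balanced* if $t_F$ acts as zero on every $F(L,N)$.

On bimodules, $t$ is the action of a class in $\pi_1(\mathbb F_p\otimes_{\mathbb S}\mathbb F_p)$. This class dies in $\mathbb F_p$. So $t$ is natural for all transformations, and it is naturally null on the category of linear functors and linear transformations.

Let $z:F_1\to F_2$ be any transformation between linear functors. Then $t$ is an endomorphism of the arrow $z$, of degree one, trivialized at both ends. It therefore determines a class $y(z):F_1[2]\to F_2$ such that $t_{\operatorname{fib}z}$ is the composite
$$(\operatorname{fib}z)[1]\to F_1[1]\xrightarrow{y(z)}F_2[-1]\to\operatorname{fib}z.\tag{5.1}$$
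Naturality of the trivializations gives $y(xz)=x\,y(z)$ for every linear transformation $x$.

**Lemma 5.1.** *There is a transformation of exact functors $z:\mathrm{id}\to\mathrm{id}[2p]$ on $\mathcal C$ such that $z_{\rho C}\ne0$ and every component of $y(z)$ factors through a liftable object.*

*Proof.* Regard $E=E_{\mathbb F_p}$ as an $(\mathbb F_p,\mathbb Z)$-bimodule over $\mathbb S$, with right action through $\eta_0$. It has a Postnikov sequence
$$\mathbb F_p[q]\to E\to\mathbb F_p\xrightarrow{\theta}\mathbb F_p[2p].$$
Applied pointwise, $\theta$ is a transformation $\rho\to\rho[2p]$.

Suppose $\theta_C=0$. Then $C^{(0)}\to\rho C$ has an $\mathbb F_p$-linear section, which extends to an $E$-linear map
$$C^{(1)}=E\otimes_{\mathbb F_p}\rho C\to C^{(0)}.$$
This map becomes the identity after applying $\pi_0E\otimes_E-$. Both sides are bounded below, so it is an equivalence. This contradicts Lemmas 2.1 and 3.2. Hence $\theta_C\ne0$.

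Write $[-,-]$ for homotopy classes of maps of $\mathbb F_p$-bimodules over $\mathbb S$. By Bökstedt's calculation of $THH(\mathbb F_p)$ [Bö], the group $[\mathbb F_p,\mathbb F_p[j]]$ is one-dimensional for even $j\ge0$ and zero otherwise. The fibre sequence $\mathbb F_p\otimes_{\mathbb Z}\mathbb F_p\to\mathbb F_p\xrightarrow{\sigma}\mathbb F_p[2]$ thus gives an exact sequence
$$[\mathbb F_p[2],\mathbb F_p[2p]]\xrightarrow{\sigma^*}[\mathbb F_p,\mathbb F_p[2p]]\to[\mathbb F_p\otimes_{\mathbb Z}\mathbb F_p,\mathbb F_p[2p]]\to0.$$

By adjunction, $\theta$ is a nonzero element of the last group. Lift it to $z$ in the middle group, and apply $z$ pointwise on $P$. Then $z_{\rho C}=\theta_C\neq0$.

The middle group is one-dimensional, so $\sigma^*=0$. The class $y(z)$ can be formed at the level of $\mathbb F_p$-bimodules, where it lies in the first group. It therefore factors through $\operatorname{cofib}\sigma=(\mathbb F_p\otimes_{\mathbb Z}\mathbb F_p)[1]$. Its component at $N$ factors through the liftable object $\rho\rho_*N[1]$. ∎

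### 5.2. The gluing functor

For liftable $U$, let $I_U$ be the linear functor $\hom(U,-)\otimes_{\mathbb F_p}U$. Put $I=\prod_UI_U$, with one factor for each isomorphism class.

The evaluation map $\bigoplus_UI_U\to\mathrm{id}$ extends to a linear map $I\to\mathrm{id}$. Indeed, homotopy classes of linear maps $J\to\mathrm{id}$ are linear functionals on $\pi_0(\Pi^\vee\otimes_{\Pi^e}J)$. The bimodule $\Pi^\vee$ is perfect, since $\Pi^e$ has finite global dimension. So this vector space depends on $J$ compatibly with sums and products, and a functional on a sum of vector spaces extends to their product.

Let $x:\mathrm{id}\to M$ be the cofibre of $I\to\mathrm{id}$. Define
$$F_0=\operatorname{fib}(z),\qquad F=\operatorname{fib}(xz:\mathrm{id}\to M[2p]).$$
There is a fibre sequence
$$F_0\to F\xrightarrow{a}I[2p],\tag{5.2}$$
whose connecting map is the composite $I[q]\to\mathrm{id}[q]\to F_0$.

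For liftable $U$, the map $I(U)\to U$ is split onto, so $x_U=0$. By Lemma 5.1, every component of $y(xz)=x\,y(z)$ is then zero. By (5.1), $F$ is balanced.

**Proposition 5.2.** *There is no balanced $\mathbb Z$-linear exact functor $F':\mathcal C\to\operatorname{Ind}\mathcal C$ with $F'(-,-)\cong F(-,-)$ as graded bifunctors.*

*Proof.* Suppose $F'$ exists.

*Step 1: replace $F'$ by a linear functor.* The functor $F'\rho$ is $\mathbb Z$-linear with linear target, and $\mathcal C=\widetilde{\mathcal C}\otimes_{\mathbb Z}\mathbb F_p$. So $F'\rho\simeq F''\rho$ for a linear functor $F''$. We claim that the isomorphisms $F'(L,\rho N)\cong F''(L,\rho N)$ are natural for all morphisms of $\mathcal L$, including those that do not lift.

Write $Z/p$ for the cofibre of $p$ on an object $Z$. Exact functors commute with this construction. In a linear category, $h$ gives a natural retraction $r_Z:Z/p\to Z$. Since $\rho_*\rho N_2=N_2/p$, adjunction shows that every morphism $\rho N_1\to\rho N_2$ has the form $r_{\rho N_2}\circ\rho(g)$ for some $g:N_1\to N_2/p$.

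Naturality for $\rho(g)$ is clear. For $Z=\rho N_2$, the difference between $F'(r_Z)$ and $r_{F'Z}$ factors through $t_{F'}$. Since $F'$ is balanced, these two maps agree after applying $\pi_*\hom(L,-)$. The same holds for $F''$. The equivalence $F'Z\simeq F''Z$ commutes with the natural retractions, and the claim follows.

Thus $F''(-,-)\cong F(-,-)$ on $h\mathcal C^{op}\times\mathcal L$.

*Step 2: realize $a$ by a linear map.* The Serre functor $\nu=-\otimes_\Pi\Pi^\vee$ is defined over $\mathbb Z$, so it preserves liftable objects. By Serre duality, $\hom(L,I_UN)$ is the linear dual of
$$\hom(\nu^{-1}U,L)\otimes_{\mathbb F_p}\hom(N,\nu U).$$
The Yoneda lemma therefore identifies each of the following with the functionals on the degree $2p$ part of $F''(\nu^{-1}U,\nu U)$:

- homotopy classes of linear maps $F''\to I_U[2p]$;
- maps of graded bifunctors $F''(-,-)\to I_U[2p](-,-)$ on $h\mathcal C^{op}\times\mathcal L$.

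Take the product over $U$. The map $a_*$ induced by (5.2), transported by Step 1, then comes from a linear map $F''\to I[2p]$. Let $G$ be its fibre, which is a linear functor. On $h\mathcal C^{op}\times\mathcal L$, the long exact sequences exhibit both $G(-,-)$ and $F_0(-,-)$ as extensions of $\ker a_*$ by $(\operatorname{coker}a_*)[-1]$.

*Step 3: count dimensions.* Evaluate first at $(\Pi,\Pi)$. The bimodule $F_0(\Pi,\Pi)$ consists of a copy of $\Pi$ in each of the degrees $0$ and $q$. Since $\Pi$ is liftable, $I(\Pi,\Pi)\to\Pi$ is onto. So $(\operatorname{coker}a_*)[-1]$ is the copy in degree $q$, and $\ker a_*$ is the copy in degree $0$.

Hence $G$ is a complex of bimodules with homology $\Pi$ in degrees $0$ and $q$. Its Postnikov invariant lies in
$$HH^{2p}(\Pi/\mathbb F_p)\cong H^{2p}(X;\mathbb F_p)=0,$$
where the isomorphism is that of [GS]. So $G\simeq\mathrm{id}\oplus\mathrm{id}[q]$.

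Now evaluate at $(\rho C,\rho C)$. Step 2 gives an equality of finite total dimensions:
$$\dim F_0(\rho C,\rho C)=\dim G(\rho C,\rho C)=2\dim\pi_*\operatorname{End}(\rho C).$$
But $F_0=\operatorname{fib}z$ and $z_{\rho C}\ne0$, so the left side is strictly smaller than the right. This is a contradiction. ∎

### 5.3. The triangulated category

We first record a criterion. Let $\mathcal A$ and $\mathcal B$ be full stable subcategories of a stable $\infty$-category, each with a linear structure, such that $\hom(\mathcal B,\mathcal A)=0$. Let $g:L\to N$ be a map from an object of $\mathcal A$ to an object of $\mathcal B$. The nullhomotopies $gh_L$ and $h_Ng$ of $pg$ differ by a class $t(g)\in\pi_1\hom(L,N)$, natural in $L$ and $N$. Since
$$\operatorname{End}(\operatorname{cofib}g)\simeq\operatorname{End}(L)\times_{\hom(L,N)}\operatorname{End}(N),$$
the Mayer–Vietoris sequence gives
$$p\cdot\mathrm{id}_{\operatorname{cofib}g}=0\iff t(g)\in g\circ\pi_1\operatorname{End}(L)+\pi_1\operatorname{End}(N)\circ g.\tag{5.3}$$
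If the mapping spectra from $\mathcal A$ to $\mathcal B$ are given by an exact functor $\Psi:\mathcal B\to\operatorname{Ind}\mathcal A$, then $t(g)=\pm t_\Psi g$.

To remove the indeterminacy in (5.3), we enlarge $\mathcal C$. Let
$$\mathcal C_j=\operatorname{Fun}(P\times\{0,1\}^j,\operatorname{Perf}\mathbb F_p).$$
Embed $\mathcal C_j$ in $\mathcal C_{j+1}$ by extension by zero from the face with last coordinate $1$. These embeddings preserve projective representations. Let $\mathcal C_\infty$ be their union.

The inclusion $\mathcal C=\mathcal C_0\subset\mathcal C_\infty$ has a linear left adjoint $\operatorname{tot}$, the total cofibre. By the cube construction of §2, each $N\in\mathcal C$ admits a map $N^+\to N$ that is inverted by $\operatorname{tot}$, where $N^+$ is a shift of an ordinary representation. In particular, $\pi_1\operatorname{End}(N^+)=0$.

Let $\mathcal T$ be the small stable $\infty$-category of triples
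$$(L,\ N,\ \operatorname{tot}L\to F\operatorname{tot}N),\qquad L,N\in\mathcal C_\infty.$$
It contains two copies $\mathcal A,\mathcal B$ of $\mathcal C_\infty$ with $\hom(\mathcal B,\mathcal A)=0$. After shifting the identification of $\mathcal A$, we have
$$\hom_{\mathcal T}(L,N)=\hom(\operatorname{tot}L,F\operatorname{tot}N)\qquad(L\in\mathcal A,\ N\in\mathcal B).\tag{5.4}$$
Every object of $\mathcal T$ is the cofibre of such a map $g:L\to N$. Since $F$ is balanced and $\operatorname{tot}$ is linear, $t(g)=0$. By (5.3), $p$ kills every identity map. So **$h\mathcal T$ is $\mathbb F_p$-linear.**

Suppose that $h\mathcal T$ has a dg enhancement $\mathcal T'$ over $\mathbb Z$, which we view as a $\mathbb Z$-linear stable $\infty$-category. Let $\mathcal A'$ and $\mathcal B'$ correspond to $\mathcal A$ and $\mathcal B$.

Each of $\mathcal A'$ and $\mathcal B'$ is generated by the objects corresponding to the indecomposable projectives. The graded morphism groups between these objects are concentrated in degree zero, so the dg category they span is quasi-equivalent to its homotopy category. Hence $\mathcal A'$ and $\mathcal B'$ are $\mathbb Z$-linearly equivalent to $\mathcal C_\infty$, by equivalences that match the projectives and therefore the subcategories $\mathcal C$. This gives them linear structures. Let $t'$ be the resulting operation on maps from $\mathcal A'$ to $\mathcal B'$.

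The category $h\mathcal T'$ is $\mathbb F_p$-linear. So (5.3) gives $t'(g)=0$ whenever the source and target of $g$ have $\pi_1\operatorname{End}=0$. This applies to the objects corresponding to $L^+$ and $N^+$.

By (5.4), the maps $L^+\to L$ and $N^+\to N$ induce isomorphisms on the graded morphism groups from $\mathcal A$ to $\mathcal B$. This is a statement about the homotopy category, so it also holds in $\mathcal T'$. By naturality, $t'$ vanishes on all maps between the two copies of $\mathcal C$.

The mapping complexes between these two copies thus define a balanced $\mathbb Z$-linear functor $F':\mathcal C\to\operatorname{Ind}\mathcal C$. It satisfies
$$F'(L,N)\cong F(\phi L,\psi N)$$
for some triangle autoequivalences $\phi,\psi$ of $h\mathcal C=D^b(\Pi)$.

The quiver of $\Pi$ has no oriented cycles. By Chen's theorem [C], every triangle autoequivalence of the derived category of such an algebra is isomorphic, as a triangle functor, to tensoring with a two-sided tilting complex. So $\phi$ and $\psi$ lift to linear autoequivalences of $\mathcal C$. Composing with these lifts, we may assume that $\phi$ and $\psi$ are the identity. This contradicts Proposition 5.2, and Theorem C is proved. ∎
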